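# Gaussian comparison and extreme order statistics of logarithmic REMs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minima of a general class of Gaussian logarithmic random energy models (logREMs), in any dimension, converge to a randomly shifted decorated Poisson point process. The assumptions concern only the covariance. The decoration is the biased minimal process predicted by Cao, Fyodorov and Le Doussal from replica symmetry breaking, and the intensity is proportional to the critical Gibbs measure of the same sample. We also determine the shift of the low-temperature free energy, which the replica calculation leaves unknown, in terms of the short-distance data. Finally, we show that the number of levels within height $y$ of the typical minimum is asymptotic to $\frac12Zye^y$, where $Z$ is the normalised critical partition function and the factor $\frac12$ is universal. This gives the sum of the first $k$ mean gaps up to a vanishing error.

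## I. Introduction

LogREMs describe a particle in a Gaussian potential whose covariance decays logarithmically. They freeze at a critical temperature, below which a few deep minima dominate the thermodynamics [2–4]. Using one-step replica symmetry breaking, Cao, Fyodorov and Le Doussal [1] predicted that the minima of a Euclidean logREM form a randomly shifted decorated Poisson point process (SDPPP). In their picture the shift is governed by the infrared (IR) limit of the covariance. The decoration is obtained from the ultraviolet (UV) limit, by weighting a local model with the exponential of minus its minimum. Their derivation is heuristic, assumes that this biased process has a limit, and leaves an $O(1)$ translation undetermined.

The rigorous results closest to this prediction fall into three groups.

- *Models with special structure.* The decorated limit is known for branching Brownian motion (bBm) [5, 6], branching random walks [7], the two-dimensional discrete Gaussian free field [8] and the four-dimensional membrane model [9]. These models have a branching or Markov property. In the continuum, freezing and the shape near an extremum are known for $\star$-scale invariant fields, and the frozen Gibbs measure is unique up to a constant among convolution regularisations [10, 11]. There is also a decorated limit for random unitary matrices [12].

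- *General covariances.* Ding, Roy and Zeitouni [13] proved convergence of the global minimum, and proposed the extremal process as the next problem. Ganguly and Nam [14] proved Poisson–Dirichlet statistics for the Gibbs weights and indicated how a Cox limit for the local minima follows. They showed that the number of levels up to height $y$ is $e^{(1+o(1))y}$, and raised the problem of sharpening this. Neither work identifies the decoration.

- *High order statistics.* For bBm, Brunet and Derrida [15] predicted that the number of levels grows like $ye^y$ and that the $k$-th mean gap behaves as $1/k-1/(k\ln k)$. The first prediction is proved in [16, 17].

The goal of this work is to prove the SDPPP picture from covariance assumptions alone, and to compute the constants in it. The main new step is an inequality between a local model and a much larger one. It is asymptotically saturated, and this forces the biased process to converge.

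Several tools are borrowed. The comparison with a sum of coarse, intermediate and local fields comes from [13, 18], and our Euclidean intermediate field is a version of that in [19]. The rescaling of Sect. III A is related to the invariance argument of [20]. The functional $\Theta$ below is the analogue of a known expression for the tail constant of branching processes [6, 21]. The tilting identity (17) is standard for Brown–Resnick fields [22]. The normalisation of the critical measure is that of [23]; see [24] for its universality.

The paper is organised as follows. Sect. II defines the models and states the results. Sect. III introduces the comparison fields. Sect. IV treats the UV sector, Sect. V the full process of minima, and Sect. VI the high order statistics. Two Brownian estimates are proved in the appendices.

## II. Synopsis

### A. LogREMs and their IR and UV data

Let $\Lambda_R=\{0,\dots,R-1\}^d$, $M=R^d$, $n=\ln M$ and $X=[0,1]^d$. We write $|\cdot|$ for the sup norm, and $C,c$ for positive constants that may change between lines. The potential $(V_j)_{j\in\Lambda_R}$ is centred Gaussian and satisfies three conditions as $M\to\infty$.

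**(H1) Logarithmic correlations.** Uniformly in $i,j$,
$$\operatorname{Cov}(V_i,V_j)=2d\ln\frac{R}{1+|i-j|}+O(1).$$

**(H2) IR data.** For each $\delta>0$, $\operatorname{Cov}(V_i,V_j)-\mathcal C(i/R,j/R)\to0$ uniformly on $|i-j|\ge\delta R$. Here $\mathcal C(\xi,\xi')+2d\ln\|\xi-\xi'\|$ extends continuously to $X^2$, for some norm $\|\cdot\|$.

**(H3) UV data.** For each $x\in\mathbb Z^d$, $\frac12\mathbb E(V_{j+x}-V_j)^2\to\gamma(x)$ uniformly in $j$.

We call half the variance of the increments of a field its *variogram*. In the notation of [1], $\gamma(i-j)=f_{ii}-f_{ij}$. By (H1), $\gamma(x)=2d\ln(1+|x|)+O(1)$. Since $\sqrt\gamma$ is subadditive, this implies $\inf_{x\ne0}\gamma(x)>0$.

Define the *compensated* potential, its centred version and the critical Gibbs measure by
$$Y_j=V_j+n+\tfrac12\operatorname{Var}V_j,\qquad y_j=Y_j-\mu_n,\qquad Z_M=\sqrt n\sum_je^{-Y_j}\delta_{j/R},\tag{1}$$
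where $\mu_n=\frac32\ln n$. If $\operatorname{Var}V_j=2n+f_0$, then $Y_j=V_j+2n+f_0/2$.

Let $W$ be the centred Gaussian field on $\mathbb Z^d$ with $W_0=0$ and variogram $\gamma$. The *local logREM* is $u_x=W_x+\gamma(x)$, restricted to a box $\Lambda_L$ of $N=L^d$ sites. Let $x_*$ be the position of its minimum $u_{\min}$, and put $z_\beta=\sum_{x\in\Lambda_L}e^{-\beta u_x}$. The *biased law* $\nu_L$ is given by
$$\mathbb E_{\nu_L}F(v)=\frac{\mathbb E\big[e^{-u_{\min}}F\big((u_{x_*+x}-u_{\min})_{x\in\mathbb Z^d}\big)\big]}{\mathbb E\,e^{-u_{\min}}},\tag{2}$$
with the value $+\infty$ outside the box. By (17) below, this agrees with the constant-variance definition in [1].

### B. Main results

**Theorem 1 (UV sector).** *Let $\gamma(x)=2d\ln(1+|x|)+O(1)$ be a variogram on $\mathbb Z^d$. Then the limit*
$$\kappa=\lim_{N\to\infty}\frac{\sqrt{\ln N}}{N}\,\mathbb E\,e^{-u_{\min}}\tag{3}$$
*exists in $(0,\infty)$, and $\nu_L$ converges weakly to a law $\nu$. Under $\nu$, almost surely, $0<v_x<\infty$ for $x\neq0$ and $v_x\to\infty$ as $|x|\to\infty$. For every $\beta>1$,*
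$$\kappa_\beta:=\lim_{N\to\infty}\frac{\sqrt{\ln N}}{N}\,\mathbb E\,z_\beta^{1/\beta}=\kappa\,\mathbb E_\nu\Big(\sum_xe^{-\beta v_x}\Big)^{1/\beta}<\infty.\tag{4}$$

Take any $r_M\to\infty$ with $r_M/R\to0$. Let $\eta_M$ be the point process of triples
$$\big(j/R,\;y_j,\;(Y_{j+x}-Y_j)_{x\in\mathbb Z^d}\big),$$
where $j$ runs over the sites that minimise $Y$ within distance $r_M$. Point processes are tested against bounded continuous functions that vanish for large $y$.

**Theorem 2 (minima and freezing).** *Under (H1)–(H3), $(Z_M,\eta_M)$ converges in law to a pair $(Z,\eta)$. The measure $Z$ is finite, nonzero and non-atomic, and its law depends only on $\mathcal C$. Given $Z$, the process $\eta$ is Poisson with intensity*
$$\frac{\sqrt\pi\,\kappa}{2}\;Z(d\xi)\;e^y\,dy\;\nu(dv).\tag{5}$$
*Jointly, $\sum_j\delta_{y_j}$ converges to the SDPPP $\sum_{(\xi,y,v)\in\eta}\sum_x\delta_{y+v_x}$. For $\beta>1$ and $t\in\mathbb R$,*
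$$\mathbb E\exp\Big(-\sum_je^{\beta(t-y_j)}\Big)\to\mathbb E\exp\Big(-\frac{\sqrt\pi}{2}\,\Gamma(1-1/\beta)\,\kappa_\beta\,e^tZ(X)\Big).\tag{6}$$

In [1] the free energy is centred at $-2n+\frac12\ln n+a_0$ for $\beta=1$ and at $-2n+\frac32\ln n+a_1$ for $\beta>1$, with unknown constants. Comparing (6) with $Z_M\to Z$ gives
$$a_1-a_0=-\ln\Big[\frac{\sqrt\pi}{2}\,\Gamma(1-1/\beta)\,\kappa_\beta\Big].$$
The replica expression for this shift contains $\lim N^{-1}\mathbb Ez_\beta^{1/\beta}$. By (4) that limit is zero, and the factor $\sqrt{\ln N}$ is needed.

The hypotheses hold for the interval model of [1] without endpoint charges, for any proper arc of the circular $1/f$-noise model, and for the discrete free field in a bulk square. The conclusions extend to the whole circle. Indeed, by rotation invariance a short omitted arc has the law of a short piece of the retained one, whose contribution vanishes with its length because $Z$ has no atoms.

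### C. Higher order statistics

Let $\bar g_k$ be the mean of the $k$-th gap of the limiting SDPPP. Let $0=v_{\min,0}\le v_{\min,1}\le\cdots$ be the ordered values of $v$.

**Theorem 3.** *Under (H1)–(H3), for every $\varepsilon>0$,*
$$\lim_{y\to\infty}\limsup_{M\to\infty}\mathbb P\Big(\Big|\frac{\#\{j:y_j\le y\}}{ye^y}-\frac{Z_M(X)}2\Big|>\varepsilon\Big)=0.\tag{7}$$
*For $0\le t<1$,*
$$\sum_{k\ge1}\bar g_kt^k=-\ln\Big(1-\sum_{j\ge1}t^j\,\mathbb E_\nu\big[e^{-v_{\min,j-1}}-e^{-v_{\min,j}}\big]\Big).\tag{8}$$
*As $k\to\infty$, with $\gamma_E$ Euler's constant,*
$$\bar g_1+\dots+\bar g_k=\ln k-\ln\ln k+\gamma_E+\ln(\sqrt\pi\,\kappa)+o(1).\tag{9}$$

The UV data drop out of (7). Equation (9) is the summed form of the Brunet–Derrida law, and shows that the gaps alone determine the constant in (5).

The counterpart of (8) in [1] has $t^j/j!$ in place of $t^j$. The factorial must be removed, since it would make the sum of all mean gaps finite.

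## III. Comparison fields

We use two results of [13], whose assumptions (A.0) and (A.1) follow from (H1) for $V/\sqrt{2d}$. By Theorem 1.2 there, $\min_jy_j$ is tight. By Lemma 3.3 there, for every $T$,
$$\lim_{r\to\infty}\limsup_{M\to\infty}\mathbb P\big(\exists\,i,j:\ r<|i-j|<R/r,\ \ y_i,y_j\le T\big)=0.\tag{10}$$

We also use Slepian's inequality. Of two Gaussian vectors with equal means and variances, the one with larger covariances is less likely to have some coordinate below its threshold. The thresholds may be random if they are independent of the vectors.

### A. Changing the variance

Let $V$ satisfy (H1). For $s\in\mathbb R$ put $V^s_j=V_j\sqrt{(2n+s)/\operatorname{Var}V_j}$, and let $Y^s$ be its compensated version.

**Lemma 1.** *For fixed $s$ and large $n$,*
$$Y^s_j-Y_j=O\big((1+|Y_j|)/n\big),\tag{11}$$
$$\mathbb E\sum_j(1+|Y^s_j|)\,e^{-Y^s_j}\,\mathbf 1\{|Y_j|>n^{2/3}\}=O(e^{-n^{1/4}}),\tag{12}$$
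*and (12) also holds with $Y$ in place of $Y^s$. Passing from $V$ to $V^s$ multiplies each covariance by a factor*
$$1+\frac{s+O(1)}{2n}.\tag{13}$$
*The same holds for each value of the variogram, up to an additive $O(1/n)$. The last two error bounds do not depend on $s$.*

*Proof.* Put $\sigma_j^2=\operatorname{Var}V_j$ and $\Delta=2n+s-\sigma_j^2$. Then
$$Y_j^s-Y_j=\Big(\frac{\Delta}{4n}+O(n^{-2})\Big)\big(Y_j-2n+O(1)\big)+\frac\Delta2,$$
which is (11). Under the probability weight $e^{n-Y_j^s}$ or $e^{n-Y_j}$, the variable $Y_j$ is Gaussian with mean $O(1)$ and variance $2n+O(1)$. This gives (12).

Covariances are multiplied by $(2n+s)/(\sigma_i\sigma_j)$. The variogram is reduced by $(\sigma_i-\sigma_j)^2/2=O(1/n)$ and then multiplied by the same factor. ∎

### B. Two models for the intermediate scales

Let $m$ be large, and let $\mathcal B\subset\mathbb Z^d$ lie in a cube of side $2e^{m/d}$. To each $b\in\mathcal B$ attach a Brownian motion $S_t(b)$, $0\le t\le m$, with mean $2t$ and variance $2t$. We couple these motions in two ways.

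In the *tree field*, two sites share their increment at time $t$ if they lie in the same dyadic cube of side $2^{\lfloor(m-t)/(d\ln2)\rfloor}$. Increments in different cubes are independent. There are at most $Ce^t$ distinct paths up to time $t$. For $b\ne b'$ the final covariance is at most $2m-2d\ln|b-b'|+C$.

In the *Euclidean field* with range $B\ge1$, the increments have covariance $2\rho_t(b-b')\,dt$, where
$$\rho_t(x)=\prod_{\alpha=1}^d\big(1-e^{(t-m)/d}|x_\alpha|/B\big)_+ .$$
With $\omega=d|x|/B$ we have $1-\rho_t(x)\le\min(1,\omega e^{(t-m)/d})$. Hence the final variogram is at most
$$2d\,\big(\min(\omega,1)+\ln_+\omega\big).\tag{14}$$

Given thresholds $T_b$ independent of $S$, and a starting height $h$, define
$$P_m(h)=\mathbb P\big(\exists b:\ h+S_m(b)-\mu_m<T_b\big),$$
$$\Phi(y)=e^{-(y-h+\mu_m)^2/4m}\;e^{y-m}\sum_b\mathbb P(T_b>y).$$

**Lemma 2.** *For the tree field and $\varepsilon\in(0,1)$, there is $C_\varepsilon$ such that, for large $m$ and all $h\ge0$, $A\ge1$,*
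$$P_m(h)\le(h+A)e^{-h}\Big[C_\varepsilon e^{-A-h^2/12m}+\frac{1+\varepsilon}{2\sqrt\pi}\int_{-A}^\infty(y+A)\Phi(y)\,dy\Big].\tag{15}$$

**Lemma 3.** *For the Euclidean field, let the $T_b$ be i.i.d. Suppose that $e^y\mathbb P(T_b>y)\le\chi(y)+D/m$ for $y\ge0$, where $\sup\chi+\int_0^\infty y\chi(y)\,dy\le D$. For $\varepsilon\in(0,1)$ there is $h_0=h_0(\varepsilon,D,B)$ such that, for $h\ge h_0$ and $m\ge h_0^2$,*
$$P_m(h)\ge\frac{1-\varepsilon}{2\sqrt\pi}\,e^{-h}\int_{h_0}^\infty m\,(1-e^{-hy/m})\,\Phi(y)\,dy.\tag{16}$$

The proofs are in Appendices A and B. The two bounds have the same leading constant, so we never need to compare the two fields with each other.

## IV. The UV sector

### A. Thresholds

Put $\ell=\ln N$ and $w_x=W_x-N^{-1}\sum_{x'\in\Lambda_L}W_{x'}$. The average of $\gamma(x-x')$ over $x'\in\Lambda_L$ is $2\ell+O(1)$, uniformly in $x\in\Lambda_L$. Therefore $w$ satisfies (H1) on $\Lambda_L$. Let $U$ and $U^s$ be the compensated versions of $w$ and $w^s$.

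The Cameron–Martin formula gives, for $x\in\Lambda_L$,
$$\mathbb E\big[e^{-U_x}F\big((U_{x+x'}-U_x)_{x'\in\Lambda_L-x}\big)\big]=N^{-1}\,\mathbb E\,F\big((u_{x'})_{x'\in\Lambda_L-x}\big).\tag{17}$$
This holds for any compensated field with variogram $\gamma$, including $u+\ell$. Summing over the position of the minimum shows that $U$ may replace $u$ in (2).

Call random thresholds $a=(a_x)_{x\in\mathbb Z^d}$, with values in $[-\infty,\infty)$, *admissible* if:

- they are independent of all Gaussian fields;
- for some period $p$, their restrictions to the cubes $pb+\Lambda_p$, $b\in\mathbb Z^d$, are i.i.d.;
- $\mathbb Ee^{\beta a_x}<\infty$ for some $\beta>1$ and all $x$.

Set
$$T_L(a)=\max_{x\in\Lambda_L}(a_x-U_x),\qquad H(T)=\mathbb E\,e^T,\qquad\Theta(T)=\mathbb E\,T_+e^T,$$
and define $T_L^s(a)$ in the same way from $U^s$. By (17),
$$H_L(a):=H(T_L(a))=N^{-1}\,\mathbb E\max_{x\in\Lambda_L}e^{a_x-u_x}.\tag{18}$$

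By (11) and (12), replacing $T_L$ by $T_L^s$ changes $H$ and $\Theta$ by a factor $1+o(1)$ and an additive $o(1)$. For $H$ the additive error is $O(e^{-\ell^{1/4}})$. On the other hand, (13) shows that for sufficiently large fixed $s$, and all large $L$,
$$\text{variogram of }w^{-s}\;<\;\gamma\;<\;\text{variogram of }w^{s}\tag{19}$$
at all pairs of distinct sites.

### B. A local-global inequality

**Proposition 4.** *For admissible $a$, the limit $\theta(a)=\lim_{L\to\infty}\sqrt{\pi\ell}\,H_L(a)$ exists and is finite. It is unchanged if $a$ is translated in space. For each $s$, $\Theta(T^s_L(a))\to\theta(a)$ along multiples of $p$.*

*Moreover, there are $s$ and $L_0$, depending only on $\gamma$, such that for all multiples $L\ge L_0$ of $p$, all $A\geq1$ and all $\varepsilon\in(0,1)$,*
$$\theta(a)\le C_\varepsilon e^{-A}+(1+\varepsilon)\big[\Theta(T_L^s(a))+A\,H(T_L^s(a))\big].\tag{20}$$
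*The constant $C_\varepsilon$ does not depend on $a$ or $L$.*

*Proof.* Fix $L$ and cover a much larger box $\Lambda_R$ by blocks $Lb+\Lambda_L$. Put $m=n-\ell$, so that there are $(1+o(1))e^m$ blocks. We compare two fields on $\Lambda_R$:

- $U^0+\sqrt s\,\mathsf N+s/2$, where $U^0$ belongs to the box $\Lambda_R$ and $\mathsf N$ is a single independent standard Gaussian;
- the tree field $S_m(b)$, plus independent copies of $U^s$ in the blocks.

Both have mean $2n+s/2$ and variance $2n+s$. Within a block, the second has smaller covariances for large $R$, by (13) and (19). Between distinct blocks, the first has covariance at least $2m-2d\ln|b-b'|+s-C$. This exceeds the tree covariance if $s$ is large.

Let $\widetilde T_R=T_R^0(a)-\sqrt s\,\mathsf N-s/2$. Slepian's inequality gives
$$\mathbb P(\widetilde T_R>t)\le P_m(t+\mu_m),$$
where the $T_b$ are copies of $T_L^s(a)$. For $z>0$ put $F_R(z)=ne^{z\sqrt n}\,\mathbb P(\widetilde T_R>z\sqrt n)$. Since $\int_{-A}^\infty(y+A)e^y\mathbb P(T>y)\,dy\le\Theta(T)+AH(T)$, Lemma 2 yields
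$$\limsup_{R\to\infty}F_R(z)\le C_\varepsilon ze^{-A-z^2/12}+(1+\varepsilon)\big[\Theta(T_L^s)+AH(T_L^s)\big]\frac{ze^{-z^2/4}}{2\sqrt\pi}.\tag{21}$$

Lemma 2 also gives $F_R(z)\le Ce^{-cz}$ uniformly in large $R$. To see this, split the integral in (15) at $y=z\sqrt n/2$ and use $\mathbb Ee^{\beta T_L^s}<\infty$. For negative $t$, use Lemma 2 on $[-\mu_m,0]$ and the trivial bound below $-\mu_m$. This gives $\int_{-\infty}^0e^t\mathbb P(\widetilde T_R>t)\,dt=O(\mu_m^2m^{-3/2})$. Consequently,
$$\sqrt n\,H(\widetilde T_R)=\int_0^\infty F_R\,dz+o(1),\qquad\Theta(\widetilde T_R)=\int_0^\infty zF_R\,dz+o(1).\tag{22}$$
Integrating out $\mathsf N$ leaves $H$ unchanged and changes $\Theta$ by $O(H)$. So (22) holds for $T_R(a)$ as well. In particular $H_R(a)\to0$ and $\Theta(T_R(a))$ is bounded.

Let $\theta$ be the lower limit of $\Theta(T_L(a))$ along multiples of $p$. In (21), send $L\to\infty$ along a sequence attaining it, then $A\to\infty$, then $\varepsilon\to0$. We obtain
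$$\limsup_RF_R(z)\le F(z):=\theta\,\frac{ze^{-z^2/4}}{2\sqrt\pi}.$$
Now $\int_0^\infty zF\,dz=\theta$, whereas $\liminf\int_0^\infty zF_R\,dz=\theta$ along multiples of $p$. The bound is therefore saturated. Dominated convergence gives $\int z(F_R-F)_+\,dz\to0$, and hence $\int z|F_R-F|\,dz\to0$. As $F_R$ is bounded, (22) shows that along multiples of $p$,
$$\Theta(T_R(a))\to\theta,\qquad\sqrt n\,H_R(a)\to\int_0^\infty F\,dz=\theta/\sqrt\pi.$$

The expectation in (18) increases with the box. Any cube lies between two cubes whose corners and sides are multiples of $p$, and whose sides differ by $O(p)$. This extends the limit of $\sqrt\ell\,H_L$ to all $L$ and to all translates of $a$. Finally, integrating (21) against $z\,dz$ gives (20). ∎

### C. Sparse thresholds

Let the $a^q_x$ be independent, equal to $0$ with probability $q$ and to $-\infty$ otherwise.

**Proposition 5.** *As $q\to0$, $\theta(a^q)\sim q\ln(1/q)$.*

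*Proof.* Define $t$ by $qte^t=1$, and put $a=a^q+t$. Since $\theta(a)=e^t\theta(a^q)$ and $t\sim\ln(1/q)$, we must show that $\theta(a)\to1$.

For fixed $L$, bounding the maximum by a sum gives
$$H(T_L^s(a))\le qe^t\to0,\qquad\Theta(T_L^s(a))\le qe^t(t+C_L)\to1.$$
So (20) implies $\limsup\theta(a)\le1$.

For the lower bound, take the Euclidean field with $m=n$ and $\mathcal B=\Lambda_R$. By (14), for a large fixed $B$ its variogram is below that of $U^0$. Apply Slepian's inequality and Lemma 3, with $T_b=a_b$, $D=2$ and $h=z\sqrt n+\mu_n$:
$$\liminf_R\,ne^{z\sqrt n}\,\mathbb P\big(T_R^0(a)>z\sqrt n\big)\ge(1-\varepsilon)\frac{ze^{-z^2/4}}{2\sqrt\pi}\int_{h_0}^tqye^y\,dy.$$
Integrate against $z\,dz$ and use Fatou's lemma. This gives $\theta(a)\ge(1-\varepsilon)\int_{h_0}^tqye^y\,dy$, and the integral tends to $1$. ∎

In particular $\theta(0)\ge\theta(a^q)>0$ for small $q$. This proves (3), with $\theta(0)=\sqrt\pi\,\kappa$.

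### D. Convergence of the biased minima

We complete the proof of Theorem 1 in five steps.

*Step 1: low values stay near the minimum.* Colour the cubes $pb+\Lambda_p$ independently with two equally likely colours. Let $a$ be $0$ on the first colour and $-\infty$ on the second, and let $a'$ be the reverse. Then $\Theta(T_p^s(a))=\frac12\Theta(T_p^s(0))$. So (20) with $L=p$ gives $\limsup_{p\to\infty}\theta(a)\le\theta(0)/2$. Also,
$$\mathbb E\min\big(e^{T_L(a)},e^{T_L(a')}\big)=2H_L(a)-H_L(0).$$
The lowest site at distance at least $p$ from $x_*$ has the opposite colour to $x_*$ with probability $\frac12$. The left side is therefore at least $\frac12H_L(0)\,\mathbb E_{\nu_L}\max_{|x|\ge p}e^{-v_x}$. Hence
$$\lim_{p\to\infty}\limsup_{L\to\infty}\mathbb E_{\nu_L}\max_{|x|\ge p}e^{-v_x}=0.\tag{23}$$
Let $\nu$ be any subsequential limit of $\nu_L$ in the compact space $[0,\infty]^{\mathbb Z^d}$. By (23), $v_x\to\infty$ under $\nu$.

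*Step 2: representation of $\theta$.* Let $\sigma$ be independent and uniform on $\Lambda_p$. We claim that
$$\theta(a)=\sqrt\pi\,\kappa\;\mathbb E\max_xe^{a_{\sigma+x}-v_x},\qquad v\sim\nu.\tag{24}$$
Averaging (18) over the $p^d$ translates of $a$ gives $H_L(0)\,\mathbb E\max_xe^{a_{\sigma+x}-v_x}$, with $v\sim\nu_L$. If $a$ is bounded above, (24) follows from Proposition 4 and (23).

In general, let $a^{>t}$ equal $a$ where $a>t$, and $-\infty$ elsewhere. Then $0\le\theta(a)-\theta(\min(a,t))\le\theta(a^{>t})$. The last term tends to zero, by (20) with $L$ fixed, $t\to\infty$ and then $A\to\infty$. Monotone convergence gives (24).

Now take independent thresholds with $\mathbb P(a_x\le y)=\exp(-e^{-\beta y})$. Averaging over them turns $\max_xe^{a_x-u_x}$ into $\Gamma(1-1/\beta)z_\beta^{1/\beta}$. So (24) gives (4), and
$$\theta(a)=\sqrt\pi\,\Gamma(1-1/\beta)\,\kappa_\beta.\tag{25}$$

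*Step 3: the values are finite.* Fix a lattice vector $\mathbf e\ne0$. The field $U'_x=2U_x-U_{x+\mathbf e}+2\gamma(\mathbf e)$ is compensated. Its variogram is
$$5\gamma(x)-2\gamma(x+\mathbf e)-2\gamma(x-\mathbf e)+4\gamma(\mathbf e)=\gamma(x)+O(1).$$
Proposition 4 for this variogram gives $\mathbb E\max e^{-U'_x}=O(\ell^{-1/2})$, where the maximum is over $x$ with $x,x+\mathbf e\in\Lambda_L$. Taking $x=x_*$ shows that $\mathbb E_{\nu_L}[e^{v_{\mathbf e}};v_{\mathbf e}<\infty]$ is bounded.

The event $v_{\mathbf e}=\infty$ requires $x_*$ to lie in a boundary layer. By (17) its $\nu_L$-probability is $O(\sqrt\ell/L)$. Thus $v_{\mathbf e}<\infty$ under $\nu$.

*Step 4: the minimum is unique.* The function $k(x)=\operatorname{Cov}(W_x,W_{\mathbf e})/\operatorname{Var}W_{\mathbf e}$ satisfies $k(\mathbf e)=1$ and $|k|\le C_1$ for some $C_1$. Let $\mathcal E_x(y)$ be the event that at most $J$ sites of $\Lambda_L-x$ have $u\le y$.

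For $t\in[0,1]$, the shift $u\mapsto u+tk$ maps $\mathcal E_x(C_1)$ into $\mathcal E_x(0)$. Its Cameron–Martin density depends only on $u_{\mathbf e}$. So for $\delta\le1$,
$$\mathbb P\big(\mathcal E_x(C_1),\,u_{\mathbf e}\in[0,\delta]\big)\le C\,\mathbb P\big(\mathcal E_x(0),\,u_{\mathbf e}\in[t,t+\delta]\big).$$
Integrating over $t$ bounds the left side by $C\delta\,\mathbb P(\mathcal E_x(0))$. By (17), $N^{-1}\sum_x\mathbb P(\mathcal E_x(0))$ is the mean sum of the $J$ largest weights $e^{-U_x}$, which is at most $JH_L(0)$. Therefore
$$\nu_L\big(v_{\mathbf e}\le\delta,\ \#\{x:v_x\le C_1\}\le J\big)\le CJ\delta.$$
The count is tight by (23). Letting $L\to\infty$, $\delta\to0$ and $J\to\infty$ gives $\nu(v_{\mathbf e}=0)=0$.

*Step 5: the limit is unique.* For $i\in(\mathbb Z/p\mathbb Z)^d$ put $\Xi_i=\max\{e^{-v_x}:\sigma+x\equiv i\}$, so that $\max_i\Xi_i=1$. For all $c_i>0$, deterministic periodic thresholds in (24) determine
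$$\mathbb E\max_ic_i\Xi_i=\int_0^\infty\mathbb P\Big(r\Xi\notin\prod_i[0,1/c_i]\Big)\frac{dr}{r^2}.$$
These numbers determine the measure $\int\mathbb P(r\Xi\in\cdot)\,r^{-2}dr$, and hence its angular part, which is the law of $\Xi$.

By Steps 1 and 4, $\sigma$ is the unique index at which $\Xi$ is maximal. Recentring there determines the law of $(\min_{x'\equiv x}v_{x'})_x$. This family converges to $v$ as $p\to\infty$. So all subsequential limits coincide, and Theorem 1 is proved. ∎

## V. The process of minima

### A. Separation of scales

Divide $X$ into $K^d$ equal cells indexed by $I\in\Lambda_K$, with $K$ a power of two, and put $n_K=d\ln K$. Let $G_I$ be centred Gaussian, with covariance the average of $\mathcal C$ over each pair of cells. This is a covariance, because it is the limit of that of the cell averages of $V$.

By (H2), $G$ satisfies (H1) on $\Lambda_K$. Moreover, on pairs with $|I-I'|>\sqrt K$, its covariance differs from $\mathcal C$ by $o(1)$ uniformly as $K\to\infty$.

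Let $h_I$ be the compensated version of $G_I$. By the tightness result quoted in Sect. III, $\min_Ih_I\to\infty$ in probability. With $\xi_I$ the centre of cell $I$, define
$$D_K=\frac1{\sqrt\pi}\sum_I(h_I)_+\,e^{-h_I}\,\delta_{\xi_I}.$$
Its law depends only on $\mathcal C$.

**Proposition 6.** *Partition $X$ into finitely many equal dyadic cubes $X_i$. Take $\lambda_i\ge0$ and independent admissible families $a^{(i)}$ with a common period $p$. Suppose that $c_i:=\lambda_i+\theta(a^{(i)})/2>0$, and put $a_j=a^{(i)}_j$ when $j/R\in X_i$. Then both limits below exist, and*
$$\lim_{M\to\infty}\mathbb E\Big[e^{-\sum_i\lambda_iZ_M(X_i)};\ y_j\ge a_j\ \forall j\Big]=\lim_{K\to\infty}\mathbb E\,e^{-\sum_ic_iD_K(X_i)}.\tag{26}$$

*Proof.* Introduce further independent thresholds with $\mathbb P(a'_j\le y)=\exp(-\lambda_ie^{-y}/n)$ for $j/R\in X_i$. The expectation on the left of (26) is then the probability that no $y_j$ lies below $\max(a_j,a'_j)$.

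We may assume $\operatorname{Var}V_j=2n$. Indeed, $V^0$ has the same IR and UV data as $V$, by (13). By (11) and (12), the replacement amounts to a vanishing shift of the thresholds, outside an event of vanishing probability. A common shift by $t$ only multiplies each $c_i$ by $e^t$.

*The comparison fields.* Let $L$ be a large multiple of $p$, and let $\delta=\delta_K\to0$ slowly enough. For a site $j$ at position $x$ in block $b$ of cell $I$, define
$$V^\mp_j=G_I^{\mp s}+\big(S^I_m(b)-2m\big)+w^{\pm s,b}_x,\qquad m=n-n_K-\ell\pm\delta.\tag{27}$$
Here $G$, the fields $S^I$ and the block copies $w^{\pm s,b}$ are all independent.

For $V^-$ we use tree fields. The blocks are translates of $\Lambda_L$ covering $\Lambda_R$, and each is assigned to the cell containing its corner.

For $V^+$ we use Euclidean fields with $B=1$, and leave corridors of small relative width $\zeta$. The blocks are translates of $\Lambda_L$ on a grid whose spacing is a multiple of $p$ close to $(1+\zeta)L$. We keep only the blocks at distance at least $\zeta R/K$ from the cell boundaries, and discard all other sites. Discarding sites can only increase the probability under study.

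We claim that, for $s$ large depending on $\zeta$, for large $L$ and $K$, and then for large $M$,
$$\operatorname{Cov}V^-\le\operatorname{Cov}V+2\delta,\qquad\operatorname{Cov}V\le\operatorname{Cov}V^++2\delta\tag{28}$$
entrywise, with equality on the diagonal. There are four cases.

1. *Same block.* Use (19) and (H3).
2. *Different blocks of one cell.* Put $Q=2n-2d\ln(L|b-b'|)$. By Sect. III B, the covariance of $V^-$ is at most $Q-s+C$ and that of $V^+$ is at least $Q+s-C$. By (H1), that of $V$ is at least $Q-C$, and at most $Q+C_\zeta$ on the retained sites.
3. *Different cells with $|I-I'|\le\sqrt K$.* Here $\operatorname{Cov}(G_I,G_{I'})\ge n_K-C$. By (13), rescaling moves this covariance by at least $s/2-C$ in the required direction. For large $s$ this exceeds the error $C$ or $C_\zeta$ allowed by (H1).
4. *Cells with $|I-I'|>\sqrt K$.* The covariances of $G$ and $V$ agree up to $o(1)$. Rescaling moves a positive covariance in the required direction. It moves a negative one by $O(s/n_K)$, because covariances are bounded below. These errors are absorbed by $\delta$.

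The terms $2\delta$ in (28) are produced by adding a common Gaussian $\sqrt{2\delta}\,\mathsf N$, which is a shift tending to zero in probability as $K\to\infty$. Up to this shift, Slepian's inequality bounds our probability below by that for $V^-$ and above by that for $V^+$.

*The contribution of one cell.* Given $G$, the cells are independent. The probability that some site of cell $I$ lies below its threshold is $P_m(h)$, with $h=h_I^{\mp s}+O(\delta)+o(1)$ and
$$T_b=\max_x\big(\max(a_x,a'_x)-U_x^{\pm s}\big).$$
For a block inside $X_i$, write $T=T_L^{\pm s}(a^{(i)})$ and $\Sigma=\sum_xe^{-U_x^{\pm s}}$, so that $\mathbb E\Sigma=1$. Then
$$\mathbb P(T_b>y)=\mathbb P(T>y)+\mathbb E\big[1-e^{-\lambda_i\Sigma e^{-y}/n};\ T\le y\big].$$
The last term is at most $\lambda_ie^{-y}/n$. It is asymptotic to this bound as $y\to\infty$, uniformly in $n$. Blocks that cross the boundary of some $X_i$ number $o(e^m)$, and contribute nothing to the limit of (15).

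Since $n^{-1}\int_0^\infty ye^{-y^2/4m}dy\to2$, Lemmas 2 and 3 give, for $V^-$ and $V^+$ respectively,
$$\limsup_MP_m(h)\le(h+A)e^{-h}\Big[C_\varepsilon e^{-A}+\frac{1+\varepsilon}{2\sqrt\pi}\big(\Theta(T)+AH(T)+2\lambda_i\big)\Big],$$
$$\liminf_MP_m(h)\ge he^{-h}\,\frac{(1-\varepsilon)(1-C\zeta)}{2\sqrt\pi}\big(\Theta(T)-(1+h_0)H(T)+2\lambda_i\big).$$
By Proposition 4, $\Theta(T)\to\theta(a^{(i)})$ and $H(T)\to0$ as $L\to\infty$. In particular $D$ and $h_0$ can be taken independent of $L$.

Given $\varepsilon'>0$, choose $\varepsilon$ and $\zeta$ small, then $s$ and $A$ large, then $L$ large. For all sufficiently large $h$, both bounds are then within a factor $1\pm\varepsilon'$ of $c_ihe^{-h}/\sqrt\pi$.

*Conclusion.* Multiply the factors $1-P_m$ over the cells and average over $G$. We use $\min_Ih_I\to\infty$, and Lemma 1 to replace $h_I^{\mp s}$ by $h_I$. We also use $|e^{-(1\pm\varepsilon')t}-e^{-t}|\le C\varepsilon'$ for $t\ge0$. It follows that the two expectations in (26) differ by at most $C\varepsilon'$ in the limit $M\to\infty$ followed by $K\to\infty$. The first does not depend on $K$, the second does not depend on $M$, and $\varepsilon'$ is arbitrary. So both converge, to the same limit. ∎

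### B. Proof of Theorem 2

Take $a\equiv t$ and $\lambda_i=0$ in (26). Since $\min_jy_j$ is tight and $\theta(0)>0$, the variables $D_K(X)$ are tight in $(0,\infty)$. Let $Z$ be a subsequential weak limit of $D_K$.

Let $\lambda$ be continuous and positive on $X$. Let $\phi(\xi,\sigma,y)$, with $\sigma\in(\mathbb Z/p\mathbb Z)^d$, be a finite sum of products $f(\xi)\varphi(\sigma,y)$ of nonnegative continuous functions. We require $\varphi$ to be nonincreasing in $y$, and $O(e^{-\beta y})$ at $+\infty$ for some $\beta>1$.

For fixed $\xi$, independent thresholds with $\mathbb P(a_x\le y)=e^{-\phi(\xi,x,y)}$ are admissible. By (24), their value of $\theta$ is
$$\theta_\xi=\sqrt\pi\,\kappa\int_{\mathbb R}\mathbb E\Big[1-e^{-\sum_x\phi(\xi,\sigma+x,\,y+v_x)}\Big]e^y\,dy.$$
This is continuous in the coefficients $f(\xi)$, by dominated convergence. Approximate $\lambda$ and the $f$ from above and below by dyadic step functions. Proposition 6 then gives
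$$\mathbb E\exp\Big(-\int\lambda\,dZ_M-\sum_j\phi(j/R,j,y_j)\Big)\to\mathbb E\exp\Big(-\int\big(\lambda(\xi)+\tfrac12\theta_\xi\big)Z(d\xi)\Big).\tag{29}$$

With $\phi=0$, this shows that $Z_M\to Z$ in law. Hence the law of $Z$ does not depend on the subsequence and is determined by $\mathcal C$. By tightness, (29) extends to $\lambda\ge0$. The choice $\phi=e^{\beta(t-y)}$, together with (25), gives (6).

The right side of (29) is the joint Laplace functional of $Z$ and
$$\mathcal P^p=\sum_{(\xi,y,v)\in\eta}\ \sum_x\delta_{(\xi,\;\sigma+x\bmod p,\;y+v_x)}.$$
Here $\eta$ has intensity (5), and each of its points has an independent uniform $\sigma$. The test functions that vanish for large $y$ form a cone. Its linear span contains all products whose $y$-factor is smooth and compactly supported. So $\mathcal P^p_M=\sum_j\delta_{(j/R,\,j\bmod p,\,y_j)}$ converges to $\mathcal P^p$, jointly with $Z_M$. This includes the SDPPP limit of the values.

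It remains to recover the clusters. Fix a level $T$ and $\varepsilon>0$, and choose $r$ so that the upper limit in (10) is below $\varepsilon$. Passing to the limit, the following holds with probability at least $1-\varepsilon$: any two points of $\mathcal P^p$ below $T$ whose positions are closer than $1/r$ have residues within distance $r$.

Two points of $\eta$ below $T$ at the same position would violate this with probability at least $1-((2r+1)/p)^d$. Letting $p\to\infty$ and $\varepsilon\to0$ shows that no such pair exists. Thus $Z$ has no atoms.

Now enlarge $r$ so that, with probability at least $1-\varepsilon$, the points of $\eta$ below $T$ are more than $1/r$ apart. Take $p>2r$. Outside the event in (10), the sites with $y_j<T$ form groups of diameter at most $r$, at mutual distance at least $R/r$. For large $M$, the lowest sites of these groups are exactly the $r_M$-local minima below $T$. Within a group, the residues modulo $p$ determine the relative positions.

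Consider $\eta_M$ restricted to $y<T$, with each $v_x$ replaced by $\min(v_x,T-y)$. We have shown that it is a function of $\mathcal P^p_M$ outside the event in (10). With probability at least $1-2\varepsilon$, that function is continuous at $\mathcal P^p$ and returns the same truncation of $\eta$, because each cluster has a unique minimum. Letting $\varepsilon\to0$ and $T\to\infty$ completes the proof. ∎

## VI. Level counts and gaps

We prove Theorem 3. Given $Z$, the limiting values are a translate of the decorated Poisson process with intensity $e^ydy$. Let $y_{\min,0}\le y_{\min,1}\le\cdots$ be the points of the latter, and $\mathcal N(y)$ the number below $y$.

Keep each point independently with probability $q$. The number of clusters with a kept point below $y$ is Poisson with mean $\Psi(q)e^y$, where
$$\Psi(q)=\sum_{j\ge0}q(1-q)^j\,\mathbb E_\nu e^{-v_{\min,j}}=\frac{\theta(a^q)}{\sqrt\pi\,\kappa}\sim\frac{q\ln(1/q)}{\sqrt\pi\,\kappa}\qquad(q\to0),\tag{30}$$
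by (24) and Proposition 5. Therefore
$$\mathbb E(1-q)^{\mathcal N(y)}=\exp\big(-\Psi(q)e^y\big).\tag{31}$$

The first kept point is $y_{\min,J}$, where $J$ is independent and $\mathbb P(J\ge k)=(1-q)^k$. By (31) its mean is $-\gamma_E-\ln\Psi(q)$. Since $\mathbb Ey_{\min,0}=-\gamma_E$, we obtain
$$\sum_{k\ge1}\bar g_k(1-q)^k=-\ln\Psi(q).$$
Summation by parts in (30) turns this into (8).

Next take $q=\lambda\sqrt\pi\kappa\,e^{-y}/y$ in (31), with $\lambda>0$ fixed. The right side tends to $e^{-\lambda}$, so
$$\frac{\sqrt\pi\,\kappa\,\mathcal N(y)}{ye^y}\to1\quad\text{in probability as }y\to\infty.\tag{32}$$
The count for the logREM is $\mathcal N\big(y+\ln(\sqrt\pi\kappa Z(X)/2)\big)$, so the constant $\kappa$ cancels. The joint convergence in Theorem 2 then gives (7).

Inverting (32) shows that $y_{\min,k}-\ln(\sqrt\pi\kappa\,k/\ln k)\to0$ in probability. For $q=1/k$ with $k\ge2$, both $\mathbb P(J\ge k)$ and $\mathbb P(J\le k)$ are at least $\frac14$. Each tail of $y_{\min,k}$ is thus at most four times the corresponding tail of $y_{\min,J}$.

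By (31), $y_{\min,J}$ is minus a standard Gumbel variable, translated by $-\ln\Psi(1/k)=\ln(\sqrt\pi\kappa\,k/\ln k)+o(1)$. This gives uniform integrability, so the means converge. Subtracting $\mathbb Ey_{\min,0}$ gives (9). ∎

## VII. Conclusion and outlook

For Euclidean logREMs satisfying (H1)–(H3), we have proved the SDPPP description of [1], including the identification of the decoration with the biased minimal process. We have also fixed the low-temperature shift through the constants $\kappa_\beta$, and obtained the asymptotics of the level counts and of the summed mean gaps.

Several questions remain. We have no closed form for $\kappa$ or $\nu$ in the circular model. Equation (9) does not give the expansion of an individual $\bar g_k$, which would need a finer estimate than (30). Finally, (H2) requires the regular part of the IR kernel to be continuous on the diagonal, which [13] does not require for the global minimum. We have not treated kernels without this property, nor singular background charges.

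## Appendix A: Proof of Lemma 2

All Brownian motions have variance $2$ per unit time. Put $\mu=\mu_m$ and $\hat S_t=h+S_t-\mu t/m$. Let $\mathbb Q$ be the law of one path tilted by $e^{t-S_t}$, under which $S$ has no drift.

Under $\mathbb P$, the density of $\hat S_m$ at $y$ is
$$\frac{m}{2\sqrt\pi}\,e^{y-h-m}\,e^{-(y-h+\mu)^2/4m}.\tag{A1}$$
A bridge of duration $t_0$ between heights $z,z'>0$ stays positive with probability $1-e^{-zz'/t_0}$. Also, $e^{\mu t/m}\le(1+t)^{3/2}$ for $0\le t\le m$, by concavity of the logarithm.

### 1. A curved barrier

Let $\mathsf b$ be such a bridge. Let $\psi$ be concave and Lipschitz on $[0,t_0]$, and zero at both ends. Put
$$J(\psi)=\int\sqrt{t\wedge(t_0-t)}\;(-\psi'')(dt).$$
We claim that if $J(\psi)\le1$, then
$$\mathbb P(\mathsf b+\psi>0)\le\big(1+CJ(\psi)\big)\,zz'/t_0.\tag{A2}$$

Let $\mathsf b^\circ$ be $\mathsf b$ minus its linear interpolation. The Cameron–Martin formula and integration by parts bound the left side by
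$$\mathbb E\Big[\exp\Big(\tfrac12\int\mathsf b^\circ_t\,(-\psi'')(dt)\Big);\ \mathsf b>0\Big].$$
Conditioned to be positive, $\mathsf b$ is a three-dimensional Bessel bridge. It is therefore the modulus of a three-dimensional Brownian bridge between points of moduli $z$ and $z'$, the second with a random direction. By the triangle inequality, $\mathsf b_t^\circ\le\|\mathsf B_t\|_2$, where $\mathsf B$ is a three-dimensional bridge from $0$ to $0$. Jensen's inequality bounds the conditional expectation by
$$\sup_t\mathbb E\exp\Big(\frac{J(\psi)\,\|\mathsf B_t\|_2}{2\sqrt{t\wedge(t_0-t)}}\Big)\le1+CJ(\psi).$$
This proves (A2).

### 2. First moments

Take
$$\psi(t)=\varepsilon_1\big[(1+t\wedge(m-t))^{1/4}-1\big].$$
Then $J(\psi)\le C\varepsilon_1$ uniformly in $m$. The same bound holds on any $[0,i]$ for $\psi$ minus its chord. Choose $\varepsilon_1$ so that the prefactor in (A2) is at most $1+\varepsilon$.

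By (A1) and (A2), the expected number of paths that stay above $-A-\psi$ and end below their threshold is at most the integral term of (15).

It remains to bound the probability that some path hits this barrier. Let $\tau$ be the hitting time of one path. For $i\ge1$, condition on its height $z$ above the barrier at time $i$. It then hits within one unit of time with probability at most $Ce^{-cz^2}$. So (A2) gives
$$\mathbb Q(i<\tau\le i+1)\le C\int_0^\infty\frac{(h+A)z}{i^{3/2}}\,e^{-(h-\mu-z)_+^2/4m}\,e^{-cz^2}dz\le\frac{C(h+A)}{(1+i)^{3/2}}\,e^{-h^2/12m}.$$
We used $h^2\le3[(h-\mu-z)_+^2+\mu^2+z^2]$. The final bound also holds for $i=0$, by the Gaussian tail of the Brownian minimum.

At the hitting time,
$$\frac{d\mathbb P}{d\mathbb Q}=e^{S_\tau-\tau}=e^{-\tau-h-A-\psi(\tau)+\mu\tau/m}.$$
There are at most $Ce^i$ distinct paths up to time $i+1$. The probability that any path hits is therefore at most
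$$C(h+A)\,e^{-h-A-h^2/12m}\sum_{0\le i<m}e^{-\psi(i)}.$$
The sum is bounded by a constant $C_\varepsilon$. This is the remaining term of (15). ∎

## Appendix B: Proof of Lemma 3

Call $b$ *counted* if $\hat S(b)>0$ on $[0,m]$ and $h_0\le\hat S_m(b)<T_b$. By (A1), the expected number of counted sites is the right side of (16) without the factor $1-\varepsilon$. It suffices to show that, given that $b$ is counted, it is the only counted site with probability at least $1-\varepsilon$.

### 1. Repulsion from the barrier

Write $\langle t\rangle=t\wedge(m-t)$. Call $b$ *regular* if $\hat S_t(b)\ge h_1+\langle t\rangle^{1/4}$ for all $t$, where $h_1$ will be chosen below.

Given its endpoint and threshold, a counted path is a three-dimensional Bessel bridge with both ends at least $h_0$. Such bridges are stochastically increasing in their endpoints. For $m\ge h_0^2$, the first half of the bridge from $h_0$ to $0$ has density at most $2^{3/2}e^{1/4}$ with respect to the Bessel process started at $h_0$.

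By the Dvoretzky–Erdős test, the probability that this process ever falls below $h_1+t^{1/4}$ tends to zero as $h_0\to\infty$. Time reversal treats the second half. So for any $h_1$ we can choose $h_0$ such that a counted site is regular with conditional probability at least $1-\varepsilon/2$.

### 2. A second counted site

Condition on $T_b$ and on a regular path $\hat S(b)$. For $b'\ne b$, let $r$ be the value $m-d\ln(|b-b'|/B)$, truncated to $[0,m]$. Write $\rho_t=\rho_t(b-b')$. Then $\rho_t=0$ for $t>r$, and $1-\rho_t\le de^{(t-r)/d}$ for $t<r$. At most $Ce^{m-i}$ sites have $r\in[i,i+1)$.

After time $r$ the increments of $b'$ are independent of the conditioning. Given $\hat S_r(b')=z>0$, the probability that $b'$ is counted is at most
$$e^{-(m-r)-z+\mu(m-r)/m}\;\mathbb Q_z\big[\chi(\hat S_m)+D/m;\ \hat S>0\text{ on }[r,m]\big],$$
where $\mathbb Q_z$ starts from $z$ at time $r$.

If $r\le m/2$, the killed density at $y$ is at most $Czy\,m^{-3/2}$, and the survival probability is at most $Cz\,m^{-1/2}$. The expectation is then at most $CDz\,m^{-3/2}$. If $r>m/2$, we bound it by $2D$. In both cases the probability is at most
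$$C\,e^{-(m-r)}(1+\langle r\rangle)^{3/2}\,e^{-z/2}.\tag{B1}$$

Gaussian regression gives
$$\hat S_r(b')=h+\int_0^r\rho_t\,d\hat S_t(b)+\Big(2-\frac\mu m\Big)\int_0^r(1-\rho_t)\,dt+\mathsf N',$$
where $\mathsf N'$ is independent, centred and Gaussian, with variance $2\int_0^r(1-\rho_t^2)\,dt\le4d^2$. The third term is nonnegative.

The first two terms equal $\int\hat S_t(b)\,\pi(dt)$, where $\pi$ is the probability measure on $[0,r]$ with $\pi((t,r])=\rho_t$ for $t<r$. Under $\pi$, the distance $r-t$ has an exponential tail. Regularity therefore bounds these two terms below by $h_1+\langle r\rangle^{1/4}-C$.

Averaging (B1) and summing over $b'$, the conditional expected number of other counted sites is at most
$$Ce^{-h_1/2}\sum_{i\ge0}(1+i)^{3/2}e^{-i^{1/4}/2}.$$
The constant depends only on $d$, $D$ and $B$. Choose $h_1$ so that this is below $\varepsilon/2$, and then choose $h_0$ as in Sect. B 1. ∎
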